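\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=1.25in, right=1.25in, bottom=1.5in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand\calS{{\mathcal S}}
\newcommand\calC{{\mathcal C}}
\newcommand\calX{{\mathcal X}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\hatH{{\widehat H}}
\newcommand\defn[1]{{\bf #1}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\dv{div}

\begin{document}

\title[Cohomological rigidity of flag manifolds]{Cohomological rigidity of
  flag manifolds in all Lie types, the Coxeter genus, and gradient derivations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  The automorphisms of $H^*(G/P;\QQ)$ were determined in \cite{Papadima} for
  $P$ a Borel subgroup and in \cite{Hoffman,DHZ} for $P$ maximal. We determine
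  them for every $P$ in every Lie type, along with all isomorphisms
  $H^*(G/P;\QQ)\to H^*(G'/P';\QQ)$. As a consequence, every graded isomorphism
  between the integral cohomology rings of two flag manifolds is induced by a
  diffeomorphism. We study the ring through its
  derivations (cf.\ \cite{GGK}) and its genera. Our genus is evaluation at an eigenvector of a
  Coxeter element, and it turns an automorphism into a permutation of a Weyl
  group orbit that preserves the projection to the Coxeter plane.
\end{abstract}

\maketitle

\section{Linear isomorphisms}

\subsection{The rings $H(D,J)$}

Let $D$ be a Dynkin diagram of finite type, numbered as in Bourbaki, with Weyl
group $W$. Let $V$ be the rational span of the roots, with simple roots
$\alpha_i$, simple reflections $r_i$ and fundamental weights $\varpi_i$. An
invariant inner product, extended bilinearly, lets us regard $\Sym V$ as
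functions on $V_\CC$. Let $f_1,\ldots,f_r$ be basic invariants of $W$, of
degrees $d_1\leq\cdots\leq d_r$.

Fix a set $J$ of \defn{marked nodes} meeting every component of $D$, and let
$U\leq W$ be generated by the $r_i$ with $i\notin J$. These data name a
\defn{flag manifold} $G/P$, whose rational cohomology is \cite{Borel}
$$ H(D,J) := S/(f_1,\ldots,f_r), \qquad S:=(\Sym V)^U. $$
We halve the cohomological degrees, and all homomorphisms are graded. The
integral cohomology is the $\ZZ$-span of the Schubert classes $\calS_w$ with
$w$ shortest in $wU$.

Any $g\colon V\xrightarrow{\sim}V'$ with $gWg^{-1}=W'$ and $gUg^{-1}=U'$
induces an isomorphism $H(D,J)\to H(D',J')$. Call these isomorphisms
\defn{linear}. Every isomorphism of marked Coxeter diagrams gives one, after
rescaling the simple roots. In particular we need not distinguish $C_n$ from
$B_n$ until \S\ref{sec:Z}.

There are two well-known families in which different Weyl groups give the same
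ring. Each has a single marked node.
\begin{enumerate}
\item[(i)] The ring $\QQ[\omega]/(\omega^{2n})$ comes from either end of
  $A_{2n-1}$ and from node $1$ of $B_n$. It also comes from node $2$ of $B_2$
  if $n=2$, and from either node of $G_2$ if $n=3$.
\item[(ii)] For $n\geq3$, node $n$ of $B_n$ gives the same ring as a spin node
  of $D_{n+1}$ (any end node, for $D_4$).
\end{enumerate}

\begin{thm}\label{thm:Q}
  Let $\phi\colon H(D,J)\to H(D',J')$ be an isomorphism.
  \begin{enumerate}
  \item[(a)] $\phi$ is a tensor product of isomorphisms between the rings of
    the components of $D$ and those of the components of $D'$.
  \item[(b)] If $D,D'$ are connected and of the same type, then $\phi$ is
    linear, except possibly when $(D,J)=(D',J')=(B_3,\{3\})$.
  \item[(c)] If $D,D'$ are connected and of different types, then the two
    marked diagrams both belong to (i) or both belong to (ii).
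  \end{enumerate}
\end{thm}

The exception in (b) is the ring of the six-dimensional quadric, whose
automorphisms are all linear once it is presented using $D_4$. Flag manifolds
being formal, Theorem~\ref{thm:Q} also classifies them up to rational homotopy
equivalence. Over $\ZZ$ there are no exceptions at all.

\begin{thm}\label{thm:Z}
  Let $X,Y$ be flag manifolds of complex semisimple groups. Every ring
  isomorphism $H^*(X;\ZZ)\to H^*(Y;\ZZ)$ is induced by a diffeomorphism
  $Y\to X$.
\end{thm}

The problem of finding these automorphisms comes from the study of self-maps
\cite{GloverHomer,Papadima2,ShigaTezuka}. Papadima solved it when every node is
marked \cite{Papadima}. With one marked node it was solved for ordinary
Grassmannians in \cite{Hoffman}, for further families in
\cite{ShigaTezuka,Duan}, and recently in all types by Duan, Huang and Zhao
\cite{DHZ}. Between these extremes most of the work concerns type $A$, where
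the description of the automorphisms in (b) was conjectured by Hoffman and
Homer \cite{HoffmanHomer}; see \cite{MR} for special cases and \cite{Mandal}
for maps between different partial flag manifolds. What we add is the case of
arbitrary $J$ in every type, and the comparison of different flag manifolds.

\subsection{Derivations and genera}

Gaetz, Goldin and Knutson \cite{GGK} probe the ring of Schubert classes in two
ways. They classify the derivations of degree $-1$ that commute with the
divided differences. They also map the ring to simpler ones, calling such a
homomorphism a \defn{genus}. Their most useful genus arises by discarding the
boundary relations in Klyachko's presentation, then choosing one component of
the resulting solution set.

We too classify derivations, and we borrow their term ``genus''. We discard the single relation $f_r$, and the
solution set becomes a union of lines, each of which gives a genus. In type
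$A_{n-1}$ this is the principal specialization $x_i\mapsto q^{i-1}$ at
$q=e^{2\pi i/n}$, which by \cite{FominStanley} is a specialization of the
$q$-Klyachko genus of \cite{NadeauTewari,GGK}. These genera classify all the
derivations (Theorem~\ref{thm:der}), and genera and derivations together pin
down the automorphisms.

\section{The Coxeter genus and the gradient derivations}

In this section and the next, $D$ is connected of rank $r\geq2$ and
$H=H(D,J)$. Write $N$ for the top degree of $H$, and $h=d_r$ for the Coxeter
number. We have $d_{r-1}<h$, and $S$ is a polynomial ring whose generators have
degrees less than $h$. Put $\zeta=e^{2\pi i/h}$.

\subsection{Discarding the top relation}

Two-colour the tree $D$, let $s_+$ and $s_-$ be the products of the simple
reflections of each colour, and let $c=s_+s_-$. We need the following classical
facts \cite[\S\S3.13, 3.17--3.19]{Humphreys}, \cite{Springer}.
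\begin{itemize}
\item The $\zeta$-eigenspace of $c$ is a line $\CC v$, and $v$ is
  \defn{regular}, meaning that it lies on no mirror. At a regular point the
  $f_i$ are local coordinates.
\item The group $\langle s_+,s_-\rangle$ acts on the \defn{Coxeter plane}
  $\Pi=\RR\,\mathrm{Re}\,v+\RR\,\mathrm{Im}\,v$ as a dihedral group of order
  $2h$. It has a fundamental sector whose interior lies in the open dominant
  chamber. Colour-preserving automorphisms of $D$ fix $\Pi$ pointwise.
\end{itemize}
From $f_i(v)=f_i(cv)=\zeta^{d_i}f_i(v)$ we get $f_i(v)=0$ for $i<r$. Invariants
separate orbits, so
$$ \calC:=\{f_1=\cdots=f_{r-1}=0\}=\bigcup_{w\in W}\CC\,wv. $$
Let $\hatH:=S/(f_1,\ldots,f_{r-1})$, which agrees with $H$ in degrees below
$h$. Call the evaluations $\hatH\to\CC$ at the points $wv$ the
\defn{Coxeter genera}.\footnote{For an ordinary Grassmannian, $\hatH$ is the
  quantum cohomology ring \cite{SiebertTian}. In general it is not.}

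\begin{prop}\label{prop:lift}
  An element of $\hatH$ that vanishes on $\calC$ is zero. The ring $H$
  determines $h$. When $h=h'$, each homomorphism $\phi\colon H\to H'$ lifts
  uniquely to $\hatH\to\hatH'$, and the lift takes $f_r$ to a scalar multiple
  of the top invariant of $W'$.
\end{prop}

\begin{proof}
  The complete intersection $\calC$ is smooth as a scheme at its nonzero
  points, since these are regular. So it is reduced, which gives the first
  claim. The Poincar\'e polynomial of $H$ is
  \begin{equation}\label{eq:poincare}
    \prod_i(1-t^{d_i})\Big/\prod_i(1-t^{e_i}),
  \end{equation}
  where the $e_i<h$ are the degrees of the generators of $S$. Hence $h$ is the
  largest order of a root of unity among its zeros. Finally $\hatH$ has all its
  generators and relations in degrees below $h$, and the kernel of $\hatH\to H$
  is generated by $f_r$.
\end{proof}

We write $\tau\colon\calC'/U'\to\calC/U$ for the map dual to the lift. It
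commutes with scalars, satisfies $(\phi y)(x)=y(\tau x)$ for $\deg y<h$, and
determines $\phi$.

\subsection{All derivations of $H$}

The \defn{gradient derivations}
$L_i\colon y\mapsto\ip{\mathrm{grad}\,f_i}{\mathrm{grad}\,y}$, familiar from
\cite{Saito}, commute with $W$. They therefore act on $S$ and on $H$. The
degree of $L_i$ is $d_i-2$, and $L_1$ is a multiple of the Euler derivation
$E\colon y\mapsto(\deg y)\,y$.

\begin{thm}\label{thm:der}
  The derivations of $H$ are generated as an $H$-module by $L_1,\ldots,L_r$.
\end{thm}

In particular there are none of negative degree, as was known
\cite{Meier,ShigaTezuka2}.

\begin{proof}
  Lift a derivation to a derivation $\delta$ of the polynomial ring $S$. It
  preserves $(f_1,\ldots,f_r)$, so $\delta f_j=a_jf_r$ in $\hatH$ for some
  $a_j\in S$. Each $L_if_j$ is an invariant of degree strictly between $0$ and
  $2h$, so it equals $m_{ij}f_r$ in $\hatH$ with $m_{ij}\in\QQ$. Up to a scalar,
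  $(m_{ij})$ is the Gram matrix of the gradients at $v$, so it is invertible.
  Subtracting an $S$-combination of the $L_i$, we may thus assume that every
  $\delta f_j$ vanishes on $\calC$. The $f_j$ are local coordinates on
  $V_\CC/U$ at the nonzero points of $\calC/U$, so all of $\delta(S)$ vanishes
  on $\calC$. Now apply Proposition~\ref{prop:lift}.
\end{proof}

By Poincar\'e duality, a derivation $\delta$ of degree $e$ has a
\defn{divergence} $\dv\delta\in H_e$, defined by
$\int\delta y=\int(\dv\delta)\,y$ for all $y\in H_{N-e}$. For an automorphism
$\phi$ and for $\lambda\in H_e$,
\begin{equation}\label{eq:div}
  \dv(\phi\delta\phi^{-1})=\phi(\dv\delta),\qquad
  \dv(\lambda E)=(N-e)\lambda,\qquad
  \dv L_i=L_i\Delta/\Delta,
\end{equation}
where $\Delta$ is the product of the positive roots that are not roots of $U$.
The first two formulas are immediate. For the third, recall that $\int y$ is a
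fixed nonzero multiple of $\sum_{w\in W/U}w(y/\Delta)$, that this sum is a
constant whenever $\deg y\leq N$, and apply $L_i$ to it.

\subsection{An aside on endomorphisms}

We do not classify the endomorphisms that fail to be invertible. For ordinary
Grassmannians this was done recently by Lin \cite{Lin}. In some other types the
Coxeter genus disposes of them at once.

\begin{prop}
  Let $D$ be $G_2$, $F_4$, $E_8$, or $B_n$ with $n$ a power of $2$, and let $J$
  be arbitrary. Then an endomorphism of $H$ is either zero in positive degrees
  or invertible.
\end{prop}

\begin{proof}
  If the lift kills $f_r$, then $\tau=0$ and we are in the first case.
  Otherwise $\tau v\neq0$. In these types the characteristic polynomial of $c$
  is irreducible, so no nonzero $\lambda\in V$ vanishes at a nonzero point of
  $\calC$. Thus $\phi$ is bijective on $H_1$. Since $H_N$ is spanned by an $N$th
  power, $\phi$ is nonzero there, and so is injective by Poincar\'e duality.
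\end{proof}

\section{One marked node}\label{sec:one}

Let $J=\{k\}$ and $\omega=\varpi_k$, so that $H_1=\QQ\omega$. After composing
with a scalar $g$, any automorphism lies in the group $\Gamma$ of automorphisms
fixing $\omega$.

\begin{thm}\label{thm:one}
  The group $\Gamma$ is induced by the automorphisms of $D$ that fix $k$,
  unless $(D,k)=(B_3,3)$, in which case it has order $2$.
\end{thm}

In substance this is the classification of \cite{DHZ}, and we do not claim it
as new. We give an independent proof, since \S\ref{sec:many} needs the action
of $\Gamma$ on the genera. In type $A$ we quote Hoffman \cite{Hoffman}: an
endomorphism of the rational cohomology of $Gr(k,n)$ that is nonzero on $H_1$
is a rescaling, composed possibly with the duality if $n=2k$.

\subsection{The outermost ring}

Identify the set $\calX=U\backslash Wv$ of Coxeter genera with the orbit
$W\omega$, by $Uwv\leftrightarrow x=w^{-1}\omega$. The function $\omega$ on
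$\calX$ becomes $x\mapsto\ip xv$, and multiplication by $\zeta$ becomes
$c^{-1}$. Let $V_\circ\subseteq V$ be the kernel of $\Phi_h(c)$, where $\Phi_h$
is the cyclotomic polynomial, and let $x_\circ$ be the orthogonal projection of
$x$ to $V_\circ$. A rational vector orthogonal to $v$ is orthogonal to the
Galois conjugates of the line $\CC v$. So $\ip xv$ and $x_\circ$ determine each
other.

\begin{prop}\label{prop:ring}
  The group $\Gamma$ acts faithfully on $W\omega$, commuting with $c$ and
  preserving each fiber of $x\mapsto x_\circ$. It fixes every point at which
  $|\ip xv|$ is largest.
\end{prop}

\begin{proof}
  Up to a constant, $|\ip xv|$ is the length of the projection of $x$ to $\Pi$.
  Let $p$ be a longest projection. For $q\in\Pi$ near $p$, the points of
  $W\omega$ maximizing $\ip{\cdot}{q}$ are exactly those projecting to $p$. A
  generic such $q$ lies in the image of the open dominant chamber under some
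  $u\in\langle s_+,s_-\rangle$, and then the only maximizer is $u\omega$. One of
  $s_\pm$ fixes $\omega$. So the longest projections come from the single orbit
  $\langle c\rangle\omega$, and each has just one preimage.

  It follows that the function $\omega^h/f_r$, on the finite set of lines of
  $\calC/U$, takes only one value of largest modulus. If $\phi\in\Gamma$
  multiplies $f_r$ by $\beta$, then the set of values is stable under
  multiplication by $\beta$, and so $\beta=1$. Therefore $\tau$ permutes
  $\calX$, preserving the function $\omega$, and everything follows.
\end{proof}

In particular $\Gamma$ is finite. A colour-preserving automorphism of $D$
fixing $k$ acts on $W\omega$ through its action on $V$.

{\em Example.} The proposition alone settles these cases.
\begin{itemize}
\item For $G_2$, $F_4$, $E_8$ and $B_2$ we have $V_\circ=V$, so $\Gamma=1$.
\item For $(B_n,1)$ and $(B_3,2)$ the projection is injective on $W\omega$, so
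  $\Gamma=1$.
\item For $(D_n,1)$ the only nontrivial fiber is a pair, exchanged by the
  diagram automorphism. By triality this covers all three end nodes of $D_4$.
\item For $(D_4,2)$ the $24$ roots project onto the roots of $G_2$. The
  nontrivial fibers are six triples, permuted cyclically by $c$. So $\Gamma$
  embeds in $S_3$, all of which is realized by diagram automorphisms.
\item For $(B_3,3)$ the orbit is a cube, projected along a body diagonal. The
  only possible nontrivial element \defn{$\iota$} of $\Gamma$ negates the two
  vertices on that diagonal and fixes the other six. It exists because the ring
  is also that of $(D_4,1)$.
\end{itemize}

\subsection{Types $B$ and $D$}\label{ssec:BD}

Using (ii), what remains is $B_n$ with $n\geq4$ and $2\leq k\leq n$, and $D_n$
with $n\geq5$ and $2\leq k\leq n-2$. In both, $h\geq8$ is even. In the usual
coordinates $H$ is generated by the power sums $p_j=x_1^j+\cdots+x_k^j$,
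together in type $D$ with $e=x_{k+1}\cdots x_n$. The diagram automorphism
$\sigma$ of $D_n$ fixes the $p_j$ and negates $e$.

Up to scale, the coordinates of a point of $\calC$ are $h/2$ roots of $z^h=1$
with distinct squares, along with one zero in type $D$. The modulus of $p_1$ is
largest when $x_1,\ldots,x_k$ are consecutive roots. So by
Proposition~\ref{prop:ring}, $\Gamma$ fixes a point $v_0$ of $\calC/U$ at which
$$ p_j=\frac{\sin jk\theta}{\sin j\theta}\quad(0<j<h),\qquad e=0,\qquad
   \text{where }\theta=\pi/h. $$

We will twice use the following fact. Normalize a $p$-adic valuation by
$\nu(p)=1$. For a root of unity $\xi\neq1$, the value $\nu(1-\xi)$ is
$1/(p^{a-1}(p-1))$ if $\xi$ has order $p^a$, and is $0$ if the order of $\xi$
is not a power of $p$.

{\em Step 1: we may assume that $\phi\in\Gamma$ fixes $H_2$.} If $k=n$ then
$p_2=0$ and $H_2=\QQ p_1^2$, so there is nothing to prove. Otherwise $k<h/2$,
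and at $v_0$
$$ \frac{p_1^2}{p_2}=\frac{\tan k\theta}{\tan\theta}
   =\frac{(1-\zeta^k)(1+\zeta)}{(1+\zeta^k)(1-\zeta)}>1. $$
Here $\zeta^k$ has order at least $3$ and $-\zeta$ has order at least $5$. So
every valuation of this number is at most $\frac12+\frac14$, and a rational
number greater than $1$ cannot have that property. The space $H_2$ is spanned
by $p_1^2$, $p_2$, and $e$ if it has degree $2$. Hence the only elements of
$H_2$ vanishing at $v_0$ are multiples of $e$. As $\phi y-y$ vanishes at $v_0$,
we are done unless $\deg e=2$. In that case $\Gamma$ preserves $\QQ e$ and acts
trivially on $H_2/\QQ e$. A finite group of such rational matrices has order at
most $2$, so $\phi$ or $\phi\sigma$ fixes $H_2$.

{\em Step 2: $\phi$ commutes with $L=\sum_ix_i^3\,\partial/\partial x_i$.} This
is the gradient derivation of degree $2$, and $Lp_j=jp_{j+2}$. By
Theorem~\ref{thm:der}, $\phi L\phi^{-1}=\epsilon L+\lambda E$ for some
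$\epsilon\in\QQ$ and $\lambda\in H_2$. Take divergences, and also apply both
sides to $p_1$ and $p_2$ and evaluate at $v_0$. This gives
\begin{align}
  (\epsilon-1)\dv L+(N-2)\lambda&=0\quad\text{in }H, \label{eq:a}\\
  (\epsilon-1)\,p_{j+2}+\lambda\,p_j&=0\quad\text{at }v_0,\text{ for }j=1,2.
  \label{eq:b}
\end{align}
Suppose $\epsilon\neq1$. If $k<n$, then \eqref{eq:b} says that
$p_3/p_1=p_4/p_2$ at $v_0$, that is,
$$ \frac{1+2\cos2k\theta}{1+2\cos2\theta}=\frac{\cos2k\theta}{\cos2\theta}. $$
This forces $\cos2k\theta=\cos2\theta$, which is false. If $k=n$, then
\eqref{eq:div} gives
$$ \dv L=\sum_ix_i^2+\sum_{i<j}(x_i^2-x_ix_j+x_j^2)=-p_1^2/2, $$
so $2(N-2)p_3+p_1^3=0$ at $v_0$. There $p_1=1/\sin\theta$ and
$p_3=-1/\sin3\theta$, and the equation becomes $2N\sin^2\theta=3$. But
$\cos(\pi/n)$ is irrational for $n\geq4$.\footnote{The equation does hold for
  $n=3$, as the existence of $\iota$ requires.}
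So $\epsilon=1$, and $\lambda=0$ by \eqref{eq:a}.

{\em Step 3.} Now $\phi$ fixes every $p_j$, which finishes type $B$. In type
$D$, an element of $\Gamma$ fixing every $p_j$ sends $e$ to a multiple of $e$
plus a polynomial in the $p_j$. As in Step 1 there are at most two such
elements, namely $1$ and $\sigma$.

\subsection{Type $E_7$}

In this subsection and the next, $F_d$ is the basic invariant of degree $d$. We
use Springer's result \cite{Springer} that $W$ contains an element having a
regular eigenvector with eigenvalue $e^{2\pi i/d}$, for $d=14,18$ in $E_7$ and
for $d=8$ in $E_6$. At such an eigenvector, all $F_{d'}$ with $d\nmid d'$
vanish.

\begin{prop}\label{prop:E7}
  Suppose $S$ is generated in degrees at most $d$, and $\phi\in\Gamma$ fixes a
  fraction greater than $d/14$ of $W\omega$. Then $\phi=1$.
\end{prop}

\begin{proof}
  Consider the plane $F_2=F_6=F_8=F_{10}=F_{12}=0$ in $V_\CC/W$. The
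  discriminant has degree $126$, so it restricts to $aF_{14}^9+bF_{18}^7$, and
  the two regular eigenvectors show that $ab\neq0$. Thus away from the origin
  the plane meets the discriminant transversally, at smooth points. Over a
  smooth point of the discriminant, $V_\CC\to V_\CC/W$ is locally a double cover
  branched along it. So the five equations define a smooth curve
  $Z\subset\mathbb P(V_\CC)$. It is connected, being a complete intersection,
  and hence irreducible.

  The lines of $\calC$ are $14\deg Z$ distinct points of $Z$. For a generator
  $y$, the polynomial $\phi y-y$ vanishes at more than $d\deg Z$ of them. By
  B\'ezout's theorem it vanishes on $Z$, hence on $\calC$.
\end{proof}

The characteristic polynomial of $c$ is $\Phi_{18}\Phi_2$. The line
$V_\circ^\perp$ is fixed by $c^2$, which has order $9$, so its stabilizer is the
parabolic subgroup of type $E_6$. The line is therefore spanned by some
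$u\in W\varpi_7$, with $\ip uu=\frac32$, and meets the root lattice in $2\ZZ u$.
Call $\ip xu$ the \defn{level} of $x\in W\omega$. The only other point that can
share a fiber with $x$ is $x-\frac43\ip xu\,u$, and the two must differ by an
element of the root lattice. So $\Gamma$ can move $x$ only if its level is a
nonzero multiple of $\frac32$.

The levels in $W\omega$ are congruent modulo $\ZZ$. The largest in absolute
value is $\ip{\varpi_k}{\varpi_7}$, and by Schur's lemma their mean square is
$\frac3{14}\ip\omega\omega$. For $k=1,3,6$ they are integers in $[-2,2]$, and
nothing moves. The other nodes are as follows.
$$
\renewcommand\arraystretch{1.2}
\begin{array}{r|cccc}
  k & 2&4&5&7\\ \hline
  \text{largest level} & 3/2&3&5/2&3/2\\
  \text{mean square} & 3/4&18/7&45/28&9/28\\
  \text{fraction that can move, at most} & 1/4&2/7&5/14&1/28\\
  \text{largest degree $d$ of a generator of $S$} & 7&4&5&12
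\end{array}
$$
The bound on the fraction comes from the two rows above it. For $k=5$ we also
use that the levels $\pm\frac52$ hold $2\cdot216$ of the $4032$ points, each
being one $W(E_6)$-orbit. Proposition~\ref{prop:E7} applies in every column, so
$\Gamma=1$.

\subsection{Type $E_6$}

\begin{prop}\label{prop:E6}
  If $y,z\in H$ are nonzero and $\deg y+\deg z\leq7$, then $yz\neq0$.
\end{prop}

\begin{proof}
  It suffices to show that $(F_2,F_5,F_6)$ is a prime ideal of $\CC[V_\CC]$. Let
  $Z$ be its zero scheme. Since $Z/W$ is irreducible, $W$ permutes the
  components of $Z$ transitively. Since $Z$ is a complete intersection
  containing the regular point $v$, it is reduced, and the number of components
  divides its degree $60$. The maximal subgroups of the rotation subgroup $W^+$
  have indices $27,36,40,45$ \cite{Atlas}, none of which divides $60$. So $W^+$
  preserves each component. Take $w\in W$ with a regular eigenvector of
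  eigenvalue $e^{2\pi i/8}$. That eigenvector is a smooth point of the cone $Z$,
  so $w$ preserves the component through it. Evaluating the product of the $36$
  positive roots there shows that $\det w=-1$. Hence all of $W$ preserves this
  component.
\end{proof}

Choose a $\Gamma$-stable space $Y$ of minimal generators of $H$, and a
$\Gamma$-stable space $R\subset\Sym Y$ of minimal relations. Their degrees are
those of the generators of $S$ and $2,5,6,8,9,12$ respectively, less some
cancelling pairs. The relations of degree below $12$ present $\hatH$, and the
last is a multiple of $F_{12}$ there. So the equivariant map
$Y^*_\CC\to R^*_\CC$ has $\calX$ as a reduced fiber. Differentiating it at a
fixed point from Proposition~\ref{prop:ring} shows that $Y\cong R$ as
$\Gamma$-modules. The relations have distinct degrees, so $\Gamma$ is an
elementary abelian $2$-group. Choose homogeneous eigenbases of $Y$ and $R$.

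Each $\phi\in\Gamma$ then has equally many odd generators and odd relations.
The odd relations vanish on the fixed subspace of $\phi$. The even ones cut out
in that subspace the fixed points of $\phi$ on $\calX$, transversally, because
the Jacobian matrix at such a point is block diagonal. By B\'ezout's theorem
with weights, the fraction of $\calX$ fixed by $\phi$ is
\begin{equation}\label{eq:fraction}
  \prod(\text{degrees of odd generators})\Big/
  \prod(\text{degrees of odd relations}).
\end{equation}
If there is just one odd generator, it divides the odd relation. By
Proposition~\ref{prop:E6} and minimality,
\begin{equation}\label{eq:reflection}
  \text{if $\phi$ has exactly one odd relation, its degree is at least $8$.}
\end{equation}

The characteristic polynomial of $c$ is $\Phi_{12}\Phi_3$. The pointwise
stabilizer of $V_\circ^\perp$ is a parabolic subgroup of rank $4$ containing
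$c^3$, whose characteristic polynomial on $V_\circ$ is $\Phi_4^2$. So $V_\circ$
is spanned by a subsystem of type $D_4$, and $x\mapsto x_\circ$ is the
restriction of weights, as in $27=8_v+8_s+8_c+1+1+1$. By symmetry we may assume
$k\leq4$.

{\em $k=1$.} The only nontrivial fiber is a triple rotated by $c$, and no
involution of it commutes with $c$.

{\em $k=3$.} The $216$ points of $W\omega$ are the sums of two weights of the
$27$ with inner product $\frac13$. Sums from two different $8$s give $96$ fibers
of size one. Sums from a $1$ and an $8$ give $24$ fibers of size two, and sums
from the same $8$ give $24$ of size three. So an involution fixes at least
$120$ points, which is more than half.

The generators of $S$ have degrees $1,2,2,3,4,5$. The invariant $F_2$ is
indecomposable in $S$. So is $F_5$, because at an eigenvector of a $5$-cycle of
$U$ with eigenvalue $e^{2\pi i/5}$, the other $F_d$ and all generators of degree
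below $5$ vanish. Thus $Y$ has degrees $1,2,3,4$ and $R$ has degrees
$6,8,9,12$. For $\phi\neq1$, the only way for \eqref{eq:fraction} to exceed
$\frac12$ is $\frac46$, which \eqref{eq:reflection} forbids.

{\em $k=2,4$.} The diagram automorphism $\sigma$ lies in $\Gamma$, and its fixed
space in $V$ is $V_\circ$. A point of $W\omega\cap V_\circ$ is alone in its
fiber, by length. So $\Gamma$ fixes every $\sigma$-fixed point of $\calX$.
Suppose a $\sigma$-even generator were odd for some $\phi$. It would vanish on
the cone over those points. Within the fixed subspace of $\sigma$ this cone is a
reduced complete intersection cut out by decomposable relations, so that is
impossible.

Hence $\Gamma$ acts faithfully on the $\sigma$-odd generators. As $-\sigma\in W$,
the $\sigma$-odd relations can only have degrees $5$ and $9$. If
$\Gamma\neq\{1,\sigma\}$, then both occur, and $\Gamma$ contains the two separate
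sign changes of the two $\sigma$-odd generators. The relation of degree $5$ is
odd for one of these, contradicting \eqref{eq:reflection}. This completes the
proof of Theorem~\ref{thm:one}.

\subsection{Telling the rings apart}

\begin{prop}\label{prop:apart}
  Parts (b) and (c) of Theorem~\ref{thm:Q} hold when $|J|=1$.
\end{prop}

\begin{proof}
  Given Theorem~\ref{thm:one}, we must show that isomorphic rings come from
  isomorphic marked Coxeter diagrams, apart from (i) and (ii). Cancel the common
  factors $1-t^d$ in \eqref{eq:poincare}. The surviving degrees are invariants
  of the ring. If only $h$ survives in the numerator, we have an end node of type
  $A$ or another member of (i). Otherwise let $h-a$ be the next surviving degree
  in the numerator:
  $$
  \begin{array}{c|ccccccc}
     & A & (D_n,1) & \text{other }B,D & F_4&E_6&E_7&E_8\\ \hline
    h & & & & 12&12&18&30\\
    a & 1& h/2-1&2&4&3&4&6
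  \end{array}
  $$
  The pair $(h,a)$ separates all types except $B_n$ from $D_{n+1}$. Those two are
  separated by $\Gamma$: outside family (ii), it is trivial in type $B$ and
  nontrivial in type $D$, and a member of (ii) can be counted as either type. So
  we may assume $D=D'$.

  In type $A$, in $D_4$ and in the exceptional types, $|U|$ determines the node
  up to a symmetry of the Coxeter diagram. In $D_n$ with $n\geq5$, the spin
  nodes are the ones with $\Gamma=1$. For nodes $k<k'\leq n-2$, put $m=n-k$ and
  $m'=n-k'$. Equality of Poincar\'e polynomials says that
  $$ \{2m',2m'+2,\ldots,2m-2\}\cup\{m\}=\{k+1,\ldots,k'\}\cup\{m'\} $$
  as multisets. This fails, since $m'$ is smaller than everything on the left.

  In $B_n$ the corresponding equation is
  $\{2m'+2,\ldots,2m\}=\{k+1,\ldots,k'\}$, with only even numbers on the left. It
  holds exactly when $k'=k+1=2m$, and then $k$ is odd. The case $k=1$ is the
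  symmetry of $B_2$. For $k\geq3$ we need more than Betti numbers. By
  Proposition~\ref{prop:lift}, the ratio of the maximum of $|\omega|^2$ on
  $\calX$ to its mean is an invariant of the ring. This ratio is
  $\sin^2k\theta/(k\sin^2\theta)$, so an isomorphism would give
  $$ k\,|1-\zeta^{k+1}|^2=(k+1)\,|1-\zeta^k|^2. $$
  At an odd prime dividing $k$ we get $\nu(1-\zeta^k)\geq\frac12$. Then
  $\zeta^k$ has order $3$, so $3k=2n$, although $k$ is odd.
\end{proof}

\section{Several marked nodes}\label{sec:many}

\subsection{Fibrations from hard Lefschetz}

Allow $D$ to be disconnected, and extend scalars to $\RR$ for the moment. For
$\lambda\in H_1=V_\RR^U$, let $H(\lambda)\subseteq H$ be the subring of
invariants of the stabilizer $W_\lambda$. It is the cohomology of a flag
manifold on which $\lambda$ is a K\"ahler class. Its top degree $N(\lambda)$ is
the number of positive roots not orthogonal to $\lambda$, and is also the largest
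exponent with $\lambda^{N(\lambda)}\neq0$. So isomorphisms preserve
$N(\lambda)$, as was exploited in \cite{BHH,HoffmanHomer,Papadima}. They preserve
much more.

\begin{prop}\label{prop:fibration}
  Any isomorphism $\phi\colon H\to H'$ takes $H(\lambda)$ onto
  $H'(\phi\lambda)$.
\end{prop}

This is an easy instance of the principle of \cite{dCM} that a Leray filtration
can be read off from a class pulled back from the base.

\begin{proof}
  Put $n=N(\lambda)$. By Leray--Hirsch, $H$ is a free $H(\lambda)$-module on $1$
  and some elements $b$ of positive degree. Let $y\in H_d$ with $2d\leq n$, and
  suppose $\lambda^{n-2d+1}y=0$. The coefficient of any $b$ in $y$ has degree
  less than $d$, where $\lambda^{n-2d+1}$ is injective on $H(\lambda)$ by hard
  Lefschetz. So these $y$ are exactly the primitive elements of $H(\lambda)$.
  They generate $H(\lambda)$ as an $\RR[\lambda]$-module, and this description
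  uses only the ring $H$ and the element $\lambda$.
\end{proof}

The set of $\lambda\in H_1$ where $N(\lambda)$ is largest is the complement of a
hyperplane arrangement. Its connected components are open faces of Weyl
chambers, and one of them is spanned by the $\varpi_i$ with $i\in J$. So we may
rechoose the simple roots of $D'$, without changing $U'$, so that
$$ \phi(\varpi_i)\in\QQ_{>0}\,\varpi'_{i'}\qquad
   \text{for a bijection }i\mapsto i'\text{ from $J$ to $J'$.} $$

\begin{proof}[Proof of Theorem~\ref{thm:Q}(a) and (c)]
  Two marked nodes $i,j$ lie in the same component exactly when
  $N(\varpi_i+\varpi_j)<N(\varpi_i)+N(\varpi_j)$. The tensor factor of a
  component is $H(\lambda)$, where $\lambda$ is the sum of its marked
  fundamental weights. So Proposition~\ref{prop:fibration} gives (a).

  For (c), suppose $|J|\geq2$. By Propositions~\ref{prop:apart}
  and~\ref{prop:fibration}, each pair $i,i'$ belongs to (i) or to (ii). Two
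  different types share two such nodes only when the ends of $A_3$ are matched
  with $B_2$, or the ends of $A_5$ with $G_2$. The top degrees are then $5\neq4$
  and $9\neq6$.
\end{proof}

\subsection{Gluing the linear maps}

\begin{proof}[Proof of Theorem~\ref{thm:Q}(b)]
  Let $|J|\geq2$, and identify $V'$ with $V$ so that the Weyl groups and the
  chosen chambers agree. By Propositions~\ref{prop:apart}
  and~\ref{prop:fibration}, the restriction of $\phi$ to $H(\varpi_i)$ is induced
  by some $g_i$ normalizing $W$. For node $3$ of $B_3$ it may instead be
  $\iota\circ g_i$, a possibility we postpone to the end. We must show that the
  $g_i$ can be taken equal.

  Each $g_i$ is a similitude, so its transpose $g_i^*$ is a positive multiple of
  $g_i^{-1}$. Thus $\mu_i:=(g_i^*)^{-1}\varpi_i$ is a positive multiple of
  $\varpi_{i'}$. The invariants of $W_{\varpi_i}$ are generated in degrees below
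  $h$, so
  $$ \tau x\in W_{\varpi_i}\,g_i^*x\qquad\text{for all }x\in\calC. $$
  Let $\tilde v\in\calC$ represent $\tau v$. Multiplying $g_i^*$ on the left by
  an element of $W_{\varpi_i}$, we arrange that $g_i^*v=\tilde v$ for every
  $i\in J$. For $w\in W$, the point $\tau(wv)$ is represented by
  $\tilde w\tilde v$ for some $\tilde w\in W$. Since $\tilde v$ is regular, we
  have $\tilde w\in W_{\varpi_i}\,g_i^*w(g_i^*)^{-1}$, that is,
  \begin{equation}\label{eq:glue}
    \tilde w^{-1}\varpi_i=g_i^*\,w^{-1}\mu_i\qquad\text{for all }i\in J.
  \end{equation}

  Fix $i\neq j$ in $J$ and let $\sigma=(g_i^*)^{-1}g_j^*$. This normalizes $W$
  and fixes $v$, so it fixes $\Pi$ pointwise. It is therefore an isometry
  preserving the dominant chamber, and induces an automorphism of the Coxeter
  diagram. Taking the inner product of two instances of \eqref{eq:glue} shows
  that
  \begin{equation}\label{eq:constant}
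    \ip{w\mu_i}{\sigma w\mu_j}\quad\text{is independent of }w\in W.
  \end{equation}

  We claim that $\sigma$ fixes the node $i'$ or the node $j'$. Let $C$ be the
  component of $D\setminus\{j'\}$ containing $i'$. For $w$ in the Weyl group of
  $C$ we have $w\mu_j=\mu_j$, and the differences $w\mu_i-\mu_i$ span the same
  space as the roots of $C$. So \eqref{eq:constant} gives $\sigma(j')\notin C$.
  Let $o$ be the center of the tree $D$, a vertex or the midpoint of an edge. If
  $\sigma(j')\neq j'$, then $\sigma(j')$ lies on the same side of $j'$ as $o$
  does. So $i'$ does not, and $i'$ is strictly farther from $o$ than $j'$ is. By
  symmetry, if $\sigma(i')\neq i'$ then $j'$ is strictly farther than $i'$. This
  proves the claim.

  So at $w=1$ the constant in \eqref{eq:constant} is $\ip{\mu_i}{\mu_j}$, which
  is positive because $D$ is connected. By Schur's lemma its average over $W$ is
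  $\frac1r\mathrm{tr}(\sigma)\ip{\mu_i}{\mu_j}$. Hence $\mathrm{tr}(\sigma)=r$
  and $\sigma=1$.

  All the $g_i$ are now one map $g$. It takes $V^U$ to $V^{U'}$, so
  $gUg^{-1}=U'$. By \eqref{eq:glue}, $\tilde w\in U\,g^*w(g^*)^{-1}$ for all $w$.
  Thus $\tau$ is induced by $g^*$, and $\phi$ by $g$.

  Finally suppose that $D=B_3$ and that $\iota$ occurs at $i=3$. It fixes the
  genus at $v$, so we can normalize as before. The right side of
  \eqref{eq:glue} for $i=3$ then acquires a sign, which is negative for some $w$.
  The $g_i$ are all equal, as $B_3$ has no diagram automorphisms. Pairing with
  \eqref{eq:glue} for another $j\in J$ at such a $w$ gives
  $\ip{\varpi_3}{\varpi_j}<0$, which is false.
\end{proof}

\section{From $\QQ$ to $\ZZ$ by divided differences}\label{sec:Z}

Let $g$ induce a linear isomorphism, and choose the simple roots of $D'$ so that
$g$ preserves dominance. Changing the simple roots changes only the complex
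structure of the manifold, so the new Schubert classes are again a basis of its
integral cohomology. Write $g\alpha_i=a_i\alpha_i'$ with $a_i>0$. The divided
differences satisfy $\partial_i'\,g=a_i\,g\,\partial_i$. A class of degree $d$
is determined by its $d$-fold divided differences, so
\begin{equation}\label{eq:schubert}
  g(\calS_w)=a_{i_1}\cdots a_{i_d}\,\calS'_w
  \qquad\text{for any reduced word }w=r_{i_1}\cdots r_{i_d}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
  The integral cohomology of a factor is a direct summand of that of a product.
  So by Theorem~\ref{thm:Q}(a) we may assume that $D$ and $D'$ are connected.

  Suppose first that $\phi$ is linear, induced by $g$. The coefficient in
  \eqref{eq:schubert} must be $1$ whenever $w$ is shortest in $wU$. This applies
  to $w=r_{i_1}\cdots r_{i_d}$ for any path $i_1,\ldots,i_d$ in $D$ that ends in
  $J$. By induction on the length of the path, every $a_i$ equals $1$. So $g$ is
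  an isomorphism of root systems, and it matches the roots of $U$ with those of
  $U'$. Write $X=K/M$ and $Y=K'/M'$ with $K,K'$ compact and simply connected.
  Then $g$ is induced by an isomorphism $K'\to K$ that matches the maximal tori
  and takes $M'$ to $M$. The resulting diffeomorphism $Y\to X$ induces $\phi$.

  It remains to treat families (i) and (ii). The manifolds in (i) are a
  projective space, an odd-dimensional quadric, and the adjoint variety of
  $G_2$. They are distinguished by their degrees $\int\omega^N=1,2,18$. The
  manifolds in (ii) are the spinor variety and the Lagrangian Grassmannian
  $LG(n,2n)$. To compare them, use the linear isomorphism from $B_n$ to $C_n$
  with $a_n=1$. The other $a_i$ are equal to each other and differ from $1$, so by
  \eqref{eq:schubert} the degrees again differ. Therefore $X$ and $Y$ are the
  same variety, and we may give them the same marked diagram, using type $D$ for
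  spinor varieties.

  By Theorem~\ref{thm:Q}(b), $\phi$ is now linear unless $X=LG(3,6)$. There
  $H_3$ has the integral basis $\calS_{(3)},\calS_{(2,1)}$ of Schubert classes,
  which are dual to each other and have square zero, and
  $\omega^3=4\calS_{(3)}+2\calS_{(2,1)}$. An integral automorphism fixing
  $\omega$ permutes these two classes up to sign, and so must fix both. Since
  $H$ is generated in degrees at most $3$, it is the identity. Thus $\phi$ is
  induced by $g=\pm1$, and is linear in this case too.
\end{proof}

Papadima \cite{Papadima2} considers, more generally, quotients of a compact
group by any connected subgroup of maximal rank. Our arguments start from a
K\"ahler class, and do not cover the quotients that lack one.

\end{document}
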